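\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CS}{\mathcal S}
\newcommand{\CF}{\mathcal F}
\newcommand{\CU}{\mathcal U}
\newcommand{\CH}{\mathcal H}
\newcommand{\bM}{\mathbf M}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HF}{HF}

\begin{document}

\title[Compactness and the Plateau problem for Lagrangian volume]
{Compactness, Rectifiability and the Plateau Problem for Lagrangian Volume}
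\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop the direct method for the volume functional on a Hamiltonian isotopy class of rational monotone Lagrangian submanifolds. A sequence of bounded volume has a subsequence with a Floer-theoretic limit, and we show that this limit determines a canonical integer rectifiable Lagrangian varifold. As a consequence, when the Floer homology of the class is non-zero, the Hamiltonian Plateau problem has a weak solution in every dimension. The solution is a non-zero, mass-minimizing, Hamiltonian stationary varifold which still satisfies the Floer intersection inequality. In a disk cotangent bundle we prove more: exact Lagrangians of bounded volume form a precompact set for the $\gamma$-distance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
This paper is about minimizing volume in a Hamiltonian isotopy class of Lagrangian submanifolds. The problem was posed by Oh \cite{Oh90,Oh93}. No general existence theorem seems to be known, even if singular minimizers are allowed; see the discussion in \cite{Or}. The usual weak notions of a surface fit the problem badly. A current remembers only the homology class, which is zero already for the Clifford torus in $\mathbb{CP}^n$. A varifold limit need not be rectifiable, and it is unclear what it retains of the isotopy class. The existence theories of \cite{SW,PR,Or} do not work within a prescribed Hamiltonian isotopy class, and the Hamiltonian stationary Lagrangians of \cite{JLS} are small and obtained by perturbation.

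\c{C}ineli, Ginzburg and G\"urel \cite{CGG} related volume to a topology that does remember the class. They conjectured that volume is lower semi-continuous in the $\gamma$-distance, proved this for tori and for highly symmetric K\"ahler manifolds, and observed that volume then extends to the Humili\`ere completion \cite{Hu}; see also \cite{CGGM}. Semi-continuity is one of three ingredients of the Federer--Fleming theory \cite{FF}. The other two are a compactness theorem and a closure theorem, which says that limits are again generalized surfaces. Neither is evident here. The completion is not locally compact \cite{ABC,GVZ}, and its points are abstract Cauchy sequences whose $\gamma$-supports can be very large \cite{Vi22}. We prove versions of both theorems and use them to construct minimizers.

The generalized surface is read off from barcodes. When a test Lagrangian $K$ is moved by a Hamiltonian $H$, an end of a bar moves at the rate $H(x)$, where $x$ is the corresponding intersection point. After passing to a limit there are no intersection points, but the ends of bars are still Lipschitz functions of $K$. We show that their derivatives are almost always evaluations at points, and these points make up the varifold. Crofton's formula limits how often they can lie in a thin slab. This forces the ends of bars to be twice differentiable in a measure-theoretic sense, which gives rectifiability.

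The link between Crofton's formula and barcodes is taken from \cite{CGG}. Deducing rectifiability from zero-dimensional slices follows the philosophy of \cite{Wh,AK}, although here sheets must not be allowed to cancel. The second-order differentiability is in the spirit of \cite{Fu}. Lemma \ref{lem:square} is a variant of Varolgunes's Mayer--Vietoris argument \cite{Va}. In cotangent bundles, precompactness was known under curvature-type bounds \cite{Ch}, and approximation by iterated cones of fibers was established in \cite{ABC,GVZ}. We combine an approximation of that kind, of bounded size, with a pigeonhole argument over a finite field.

\subsection{Main results}
Let $(M^{2n},\omega)$ be a connected symplectic manifold, closed or convex at infinity, with a compatible Riemannian metric. Let $\CL$ be a Hamiltonian isotopy class of closed connected monotone (possibly weakly exact) Lagrangian submanifolds with minimal Maslov number at least 2. We work over $\F_2$, and all Hamiltonians are compactly supported. We assume that $\CL$ is \emph{rational}:
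$$
\omega\big(H_2(M,L;\Z)\big)\subset\theta\Z\quad\text{for some }\theta>0 .
$$
This is automatic when $M$ is simply connected or $L$ is exact. We write $\hat\CL$ for the completion of $\CL$ in the $\gamma$-distance, ambient or interior as in \cite{CGG}.

For $L,K\in\CL$, record each end of each bar of the pair, modulo $\theta$, together with the length of that bar truncated at $\theta$. We call the resulting multiset $\CS(L,K)$ the \emph{weighted spectrum}. A \emph{Floer limit} $\xi$ is a function $K\mapsto\CS(\xi,K)$ which is a pointwise limit of functions $\CS(L_k,\cdot)$ with $L_k\in\CL$; see Section \ref{sec:conv}. Floer limits form a metrizable space $\overline\CL$, on which Hamiltonian diffeomorphisms act. There is a natural continuous map $\hat\CL\to\overline\CL$, so everything below applies to points of the Humili\`ere completion. The cardinality $N(\xi,K)$ of $\CS(\xi,K)$ is at least $\dim\HF(L)$. For transverse smooth Lagrangians it is the number of intersection points.

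An \emph{integral Lagrangian varifold} $V$ is given by an $\CH^n$-integrable multiplicity function $m\colon M\to\Z_{\geq0}$ such that $\{m>0\}$ is covered, up to an $\CH^n$-null set, by countably many $C^1$ Lagrangian submanifolds. Its mass measure is $\|V\|=m\,\CH^n$, and its mass is $|V|=\|V\|(M)$.

\begin{Theorem}\label{thm:closure}
There is a lower semi-continuous function $\bM\colon\overline\CL\to[0,\infty]$ with compact sublevel sets $\{\bM\leq C\}$ and, for every $\xi$ with $\bM(\xi)<\infty$, an integral Lagrangian varifold $V_\xi$ of mass $\bM(\xi)$, with the following properties.
\begin{itemize}
\item[(i)] $V_L=L$ for $L\in\CL$, and $V_{\varphi\xi}=\varphi_\#V_\xi$ for every Hamiltonian diffeomorphism $\varphi$.
\item[(ii)] If $\xi_k\to\xi$ and $\sup_k\bM(\xi_k)<\infty$, then for every open set $U\subset M$
$$
\|V_\xi\|(U)\leq\liminf\|V_{\xi_k}\|(U).
$$
\item[(iii)] Let $K_s\in\CL$ be the members of a Lagrangian tomograph and $m$ the multiplicity of $V_\xi$. Then for almost all $s$
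$$
\sum_{x\in K_s}m(x)\geq N(\xi,K_s)\geq\dim\HF(L).
$$
\end{itemize}
\end{Theorem}

In particular, every sequence in $\CL$ of bounded volume has a subsequence with a rectifiable limit. For smooth limits, the theorem reduces to the conjecture of \cite{CGG} for rational classes. Its main consequence is the following existence result.

\begin{Theorem}\label{thm:plateau}
Assume that $\HF(L)\neq0$. Then $\bM$ attains its minimum on $\overline\CL$. The varifold $V$ of a minimizer is an integral Lagrangian varifold with
$$
0<|V|\leq\inf_{L\in\CL}\vol(L),\qquad |\varphi_\#V|\geq|V|
$$
for all Hamiltonian diffeomorphisms $\varphi$. In particular, $V$ is Hamiltonian stationary. It satisfies the inequality in (iii), and its support meets every member of $\CL$.
\end{Theorem}

Both theorems are proved in Section \ref{sec:mass}, using a result proved in Section \ref{sec:rect}.

\begin{Example}
Theorem \ref{thm:plateau} applies to the Clifford torus in $\mathbb{CP}^n$ for every $n$ and every compatible metric, since its Floer homology is non-zero \cite{Cho}. It also applies to $\mathbb{RP}^n\subset\mathbb{CP}^n$. For the Fubini--Study metric, (iii) applied to the unitary images of $\mathbb{RP}^n$ gives $\min\bM=\vol(\mathbb{RP}^n)$, by the classical Crofton argument \cite{Oh90}.
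\end{Example}

In cotangent bundles, compactness holds in the $\gamma$-distance itself.

\begin{Theorem}\label{thm:compact}
Let $Q$ be a closed connected manifold and $D\subset T^*Q$ a compact set. For every $C$, the closed exact Lagrangian submanifolds $L\subset D$ with $\vol(L)\leq C$ form a precompact set for the $\gamma$-distance over $\F_2$.
\end{Theorem}

\begin{Corollary}\label{cor:compl}
Let $\CL$ be the class of the zero section of $T^*Q$, and let $\hat\CL_D\subset\hat\CL$ be the closure of $\{L\in\CL\mid L\subset D\}$. Then the sublevel sets of $\bM$ in $\hat\CL_D$ are $\gamma$-compact, and hence $\bM$ attains its minimum on $\hat\CL_D$ if this set is non-empty. Moreover, the $\gamma$-support of every $\xi\in\hat\CL$ of finite mass equals $\supp\|V_\xi\|$.
\end{Corollary}

These two results are proved in Section \ref{sec:compact}.

\begin{Remark}
The minimizers are weak solutions, and we make no claim about their regularity beyond rectifiability. We do not know whether $\min\bM$ can be strictly smaller than $\inf_\CL\vol$. Nor do we know whether Theorem \ref{thm:compact} extends to closed manifolds. Its proof uses the finiteness of the ground field.
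\end{Remark}

\section{Preliminaries}

\subsection{Notation and conventions}\label{sec:conv}
By rationality, there is a principal $\R/\theta\Z$-bundle over $M$ with a connection of curvature $\omega$ and trivial holonomy along the members of $\CL$. We fix it and equip every member of $\CL$ with a horizontal section. Hamiltonian isotopies act on these sections. A point $x\in L\cap K$ then has an \emph{action} in $\R/\theta\Z$, the difference of the two sections. We choose signs so that, when $K$ moves by the flow of $H$, the action of a transverse intersection point $x$ changes at the rate $H(x)$.

For $L\pitchfork K$, the ungraded Floer complex over $\F_2((T^\theta))$ has a barcode \cite{OhF,UZ}. Each bar is defined up to translation by $\theta\Z$, and exactly $\dim\HF(L)$ bars are infinite. The finite ends of the bars are the actions of the points of $L\cap K$. An end $a$ of a bar of length $l$ gives the point $(a,\min\{l,\theta\})$ of $\CS(L,K)$. We call the two coordinates its \emph{action} and its \emph{weight}.

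Consider all multisets in $\R/\theta\Z\times(0,\theta]$ for which the number $n_\eps$ of points of weight greater than $\eps$ is finite for every $\eps>0$. Two of them are at distance at most $\delta$ if, after deleting some points of weight at most $\delta$, they admit a bijection moving both coordinates by at most $\delta$. This metric space is complete, and a subset is precompact when every $n_\eps$ is bounded on it. By stability of barcodes \cite{UZ},
\begin{equation}\label{eq:stab}
\operatorname{dist}\big(\CS(L,K),\CS(L,\varphi_HK)\big)\leq C\sup|H|
\end{equation}
with an absolute constant $C$, and similarly in the first variable. So $\CS(L,K)$ extends by continuity to non-transverse pairs.

We define $\overline\CL$ as the closure of the set of functions $\CS(L,\cdot)$ under pointwise convergence, and we put $\CS(\varphi\xi,K)=\CS(\xi,\varphi^{-1}K)$. Changing the section over $L$ shifts all actions by a constant. We identify Floer limits that differ by such a shift, and choose representatives without comment.

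Every $\xi\in\overline\CL$ inherits \eqref{eq:stab} and has at least $\dim\HF(L)$ points of weight $\theta$ in each $\CS(\xi,K)$. By \eqref{eq:stab}, convergence in $\overline\CL$ is metrizable and is uniform on compact families of test Lagrangians. By the Arzel\`a--Ascoli theorem, a sequence $\xi_k$ has a convergent subsequence if $n_\eps(\CS(\xi_k,K))$ is bounded for each $K$ and $\eps$.

Finally, by \cite[Sect.\ 1.1]{KS}, after a suitable shift the distance between $\CS(L,K)$ and $\CS(L',K)$ is at most $C\,d_\gamma(L,L')$. The shift does not depend on $K$, because the interleaving is given by products with continuation elements between $L$ and $L'$. This yields the map $\hat\CL\to\overline\CL$.

We need one more property of Floer theory.

\begin{Lemma}\label{lem:square}
Let $H,H'\geq0$ be Hamiltonians supported in disjoint compact subsets of $M$, and set $K_{ij}=\varphi_{iH+jH'}K$ for $i,j\in\{0,1\}$. Let $\xi\in\overline\CL$, and assume that the four spectra $\CS(\xi,K_{ij})$ are finite. Then every action occurring in one of them occurs in one of the other three.
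\end{Lemma}

\begin{proof}
We prove the following for $\xi=L\in\CL$ and $0<3\delta<\theta$.
\begin{quote}
$(*)$ If one of the four spectra has a point with action $e$ and weight $>3\delta$, then another has a point of weight $>\delta$ with action within $3\delta$ of $e$.
\end{quote}
Up to an arbitrarily small change of the constants, $(*)$ passes to limits, and letting $\delta\to0$ gives the lemma. For the same reason we may perturb the data. So we assume that $H$ and $H'$ are positive exactly on open sets $O$ and $O'$ with disjoint closures and smooth boundaries, that $L\cap K$ avoids these boundaries, and that everything is generic.

Realize the Floer complex $C_{ij}$ of $(L,K_{ij})$ by chords of $iH+jH'$ from $K$ to $L$. Use homotopies $a(s)H+b(s)H'$ with $a,b$ non-increasing, and a one-parameter family of these. We obtain continuation maps $C_{11}\to C_{10},C_{01}\to C_{00}$ and a chain homotopy between the two compositions, none of which increases action.

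We claim that the total complex of this square is acyclic in every action window. It suffices to check this for the action-preserving part of its differential. By the energy identity, this part counts only stationary solutions along which the Hamiltonian does not depend on $s$. So it splits over the chords. A chord in $O$ occurs in a pair $C_{i1},C_{i0}$, and the stationary solution gives the identity map between its two copies. The case of $O'$ is symmetric. Any other chord is constant and occurs at all four corners, with identity maps along the edges. Each summand is acyclic, which proves the claim.

Thus the homology groups $h_{ij}$ in a window $(a,b]$ fit into an exact triangle
$$
h_{11}\to h_{10}\oplus h_{01}\to h_{00}\to h_{11},
$$
natural under raising the window. A basis of $h_{ij}$ is given by the bars with exactly one end in the window. Hence raising the window by $\delta$ induces the zero map when all ends in the window have weight at most $\delta$. Suppose that $(*)$ fails, and start with the window $(e-3\delta,e]$. For the other three corners, two consecutive raises by $\delta$ both induce zero. By exactness, raising by $2\delta$ induces zero for the given corner. But the bar with end $e$ survives this raise, a contradiction.
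\end{proof}

\subsection{Input from integral geometry}

\subsubsection{Varifolds}
A \emph{Lagrangian varifold} $W$ is a finite measure on the Lagrangian Grassmannian bundle of $M$. Its projection to $M$ is $\|W\|$, and $|W|=\|W\|(M)$. Convergence is tested on compactly supported continuous functions, so sequences of bounded mass have convergent subsequences. An integral Lagrangian varifold defines such a measure through its tangent planes. An $n$-density $\fd$ is integrated against $W$ by evaluating it on orthonormal frames, and $\varphi_\#W$ is defined by $\int\fd\,d(\varphi_\#W)=\int\varphi^*\fd\,dW$. See \cite{Fe,Si} for background.

\subsubsection{Tomographs and Crofton's formula}
A \emph{chart} identifies a neighborhood of some $X\in\CL$ symplectically with a fiberwise convex open neighborhood $\CU$ of the zero section in $T^*X$. Let $\pi\colon\CU\to X$ be the projection, and let $\CF$ be the convex set of $f\in C^\infty(X)$ such that the graph $K_f$ of $df$ lies in $\CU$. We regard $K_{f+\chi}$ as the image of $K_f$ under the flow of $\chi\circ\pi$, suitably cut off. This fixes the sections. The action of a transverse point of $L\cap K_{f+t\chi}$ over $y\in X$ then changes at the rate $\chi(y)$. Parameters of families will always range over the open set where the function belongs to $\CF$.

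A smooth family $f_s\in\CF$, $s\in B\subset\R^k$, is a \emph{tomograph over} an open set $O\subset X$ if $(s,y)\mapsto(y,df_s(y))$ is a submersion on $B\times O$. If $O$ is not mentioned, then $O=X$. It is \emph{linear} if $f_s=f_0+\sum s_j\chi_j$. Locally in $s$, every Lagrangian tomograph in the sense of \cite{CGG} with members in $\CL$ is given by a family $f_s$. Indeed, nearby members of $\CL$ are graphs of closed forms with periods in $\theta\Z$.

For $\rho\in C_c(B\times O)$, define a continuous, compactly supported $n$-density in canonical coordinates $x=(y,p)$ by
\begin{equation}\label{eq:density}
\fd_\rho=\int_{\{s\mid df_s(y)=p\}}\rho(s,y)\,\big|\det(dp-D^2f_s(y)\,dy)\big|\,d\sigma_x(s).
\end{equation}
Here $\sigma_x$ is the quotient of $ds$ by $dp$. Then $\lambda_W(\rho)=\int\fd_\rho\,dW$ is a Radon measure on $B\times O$. The number $\lambda_W(\rho)$ depends continuously on $W$ and on the family. If the parameters split into two groups and the first alone already gives tomographs over $O$, then $\lambda_W$ is the integral, over the second group, of the measures of these smaller tomographs. For an integral varifold $V$ with multiplicity $m$, the area formula gives Crofton's formula:
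\begin{equation}\label{eq:crofton}
\lambda_V(\rho)=\int_B\sum_{x\in K_{f_s}}m(x)\,\rho(s,\pi(x))\,ds .
\end{equation}
Almost all members of a tomograph miss any given $\CH^n$-null set.

\section{Tomographs, barcodes and mass}\label{sec:mass}

Fix $\xi\in\overline\CL$ and a chart. We write $\CS(f)=\CS(\xi,K_f)$ and $N(f)=N(\xi,K_f)$. We will often use the fact that two Lipschitz functions have the same derivative almost everywhere on the set where they agree.

For $0<\eps<\theta$, let $\CF_\eps$ be the open set of those $f$ for which $\eps$ is not a weight in $\CS(f)$. On a small $C^0$-ball in $\CF_\eps$, the number of points of weight $>\eps$ is constant. Cut the circle $\R/\theta\Z$ at a point away from their actions and list the actions in increasing order. By \eqref{eq:stab}, we obtain real-valued functions of $f$ which are Lipschitz in the $C^0$-norm. We call them \emph{selectors}. By separability, countably many such lists suffice for all rational $\eps$ and all $f\in\CF_\eps$. The sum $\Sigma_\eps(f)\in\R/\theta\Z$ of a list is well defined and locally Lipschitz on $\CF_\eps$.

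On its domain, a selector $c$ satisfies
\begin{equation}\label{eq:mono}
c(f+t)=c(f)+t\ \ \text{for }t\in\R,\qquad c(f+\chi)\geq c(f)\ \ \text{for }\chi\geq0 .
\end{equation}
The first property is clear. For the second, let $\xi=L$ and include the segment $f+t\chi$ in a linear tomograph. Near almost every parameter the actions form finitely many smooth branches, and $c$ takes its values among them. So almost everywhere $\p_\chi c=\chi(y)\geq0$ for some $y$. The general case follows by passing to the limit.

We say that a Lagrangian varifold $W$ \emph{dominates} $\xi$ if
\begin{equation}\label{eq:dom}
\int_B\rho(s)\,\p_\chi\Sigma_\eps(f_s)\,ds\leq\lambda_W(\rho\otimes\chi)
\end{equation}
for every chart, every linear tomograph $f_s=f_0+\sum s_j\chi_j$, every $\chi\geq0$ in the span of the $\chi_j$, every $\eps$, and every continuous $\rho\geq0$ compactly supported in $\{s\mid f_s\in\CF_\eps\}$. The \emph{mass} of $\xi$ is
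$$
\bM(\xi)=\inf\{|W|\mid W\text{ dominates }\xi\}.
$$

\begin{Lemma}\label{lem:dom}
\begin{itemize}
\item[(a)] Every $L\in\CL$ dominates itself. If $W$ dominates $\xi$, then $\varphi_\#W$ dominates $\varphi\xi$.
\item[(b)] If $W_k$ dominates $\xi_k$, $W_k\to W$ and $\xi_k\to\xi$, then $W$ dominates $\xi$.
\item[(c)] Let $W$ dominate $\xi$. For a linear tomograph whose span contains $1$, we have $\int\rho N(f_s)\,ds\leq\lambda_W(\rho\otimes1)$ for all $\rho\geq0$. Moreover,
$n_\eps(\CS(\xi,K))\leq C(K,\eps)\,|W|$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Near a transverse parameter, $\Sigma_\eps$ is at each point the sum of some of the smooth branches. Hence $\p_\chi\Sigma_\eps\leq\sum_{x\in L\cap K_{f_s}}\chi(\pi(x))$ almost everywhere, and we apply \eqref{eq:crofton}. The second assertion holds because $\varphi$ sends charts to charts.

(b) Near $\supp\rho$, the functions $\Sigma_\eps$ of $\xi_k$ are defined for large $k$, are uniformly Lipschitz, and converge uniformly to that of $\xi$. So both sides of \eqref{eq:dom} converge.

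(c) By \eqref{eq:mono}, $\p_1\Sigma_\eps=n_\eps$ for the constant function $1$. Thus the measure $n_\eps\,ds$, restricted to $\{f_s\in\CF_\eps\}$, is bounded by the projection of $\lambda_W$ to $B$. The supremum of these densities over rational $\eps$ is $N$, and it obeys the same bound. For the last assertion, take a small tomograph through $K$. By \eqref{eq:stab}, $N(f_s)\geq n_\eps(\CS(\xi,K))$ for all its members.
\end{proof}

Next we locate the points of the spectrum. Choose smooth functions $g_1,g_2,\ldots\geq0$ on $X$ with two properties. First, $g_1=1$ and $\iota=(g_1,\ldots,g_d)\colon X\to\R^d$ is an embedding. Second, every continuous $\chi\geq0$ is a uniform limit of functions $g_j$ supported in $\{\chi>0\}$. Put
$$
f_z=\sum z_jg_j,\qquad z\in Z=\prod[0,\eps_j],
$$
where $\eps_j\|g_j\|_{C^j}\leq2^{-j}$. We equip $Z$ with the product of the normalized Lebesgue measures. Every neighborhood of $0$ in $Z$ has positive measure.

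Call $f$ \emph{regular} if $\CS(f)$ is finite and, for each of its actions $a$, there is a point $y\in X$ such that
$$
\p_\chi c(f)=\chi(y)\quad\text{for all }\chi\in C^\infty(X)
$$
and all selectors $c$ with $c(f)\equiv a$. We then say that $a$ is \emph{located} at $y$. It is enough to check this condition on our countable collection, because near $f$ any other selector takes its values among those. Let $m_f(y)$ be the number of points of $\CS(f)$, with multiplicities, whose action is located at $y$.

\begin{Lemma}\label{lem:reg}
Let $W$ dominate $\xi$.
\begin{itemize}
\item[(a)] For every $f_0$ and almost all $z$, the function $f_0+f_z$ is regular.
\item[(b)] Let $f_s$ be a linear tomograph over $O$. For almost all $z$ and all Borel $\rho\geq0$ on $B\times O$,
$$
\int_B\sum_y m_{f_s+f_z}(y)\,\rho(s,y)\,ds\leq\lambda_W(\rho),
$$
where $\lambda_W$ is the measure of the tomograph $f_s+f_z$.
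\end{itemize}
\end{Lemma}

\begin{proof}
(a) The spectrum is almost surely finite, by Lemma \ref{lem:dom}(c) applied in the variables $z_1,\ldots,z_d$. By the theorems of Rademacher and Fubini, almost surely each of our selectors $c$ is differentiable in $z_1,\ldots,z_k$ for every $k$. By \eqref{eq:mono}, its derivative is a positive normalized functional on the span of the $g_j$. So it is given by a probability measure $\nu$ on $X$. As $c$ is $C^0$-Lipschitz and the span is dense, $\p_\chi c=\nu(\chi)$ for all smooth $\chi$. Selectors with the same value almost surely have the same $\nu$.

It remains to show that $\nu$ is a Dirac mass. For this it suffices to prove that $\nu(g_j)\nu(g_k)=0$ almost surely whenever $g_j$ and $g_k$ have disjoint supports. Suppose that both factors are positive on a set $E\subset Z$ of positive measure. Shrinking $E$, we may assume that on $E$ the spectrum is finite and $c$ is the only action in a fixed open interval $J$. Some $(z_j,z_k)$-plane meets $E$ in a set of positive area. Take a density point of this set at which $c$ is differentiable. For small $t$, there is a coordinate square of side $t$ within $O(t)$ of this point with all four corners in $E$. The values of $c$ at the corners are
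$$
c_{ab}=c_{00}+t\big(a\,\nu(g_j)+b\,\nu(g_k)\big)+o(t),\qquad a,b\in\{0,1\}.
$$
So the action $c_{11}$ occurs at no other corner. This contradicts Lemma \ref{lem:square}.

(b) Apply \eqref{eq:dom} to the linear tomograph with parameters $(s,z_1,\ldots,z_k)$, $k\geq d$, and to a function $\chi=g_j$, $j\leq k$, supported in $O$. At a regular $f$ we have $\p_\chi\Sigma_\eps=\sum m_f(y)\chi(y)$ for small $\eps$. Take the supremum over rational $\eps$ as in Lemma \ref{lem:dom}(c), and disintegrate in $z_1,\ldots,z_k$. For almost all $z$, this gives the inequality for all products $\rho'(s)g_j(y)$ with $\rho'\geq0$ in a countable dense set. Hence it holds as an inequality of measures.
\end{proof}

We can now state the main technical result. Given $W$, let $\mu=\|W\|$ and let $\Theta$ be the lower $n$-dimensional density of $\mu$. For a $C^1$ submanifold $S$ of dimension $n$, we have $\mu\geq\Theta\,\CH^n|_S$. Moreover, at $\CH^n$-almost every $x\in S$ the blow-ups of $\mu$ converge to $\Theta(x)\,\CH^n|_{T_xS}$; see \cite[Sects.\ 3 and 11]{Si}. Choose a countable union $R$ of $C^1$ Lagrangian submanifolds which maximizes $\CH^n(R\cap\{\Theta\geq1\})$. Set $m_W=\lfloor\Theta\rfloor$ on $R\cap\{\Theta<\infty\}$ and $m_W=0$ elsewhere. Then $m_W$ defines an integral Lagrangian varifold, and
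\begin{equation}\label{eq:mW}
m_W\,\CH^n\leq\|W\| .
\end{equation}
By maximality, $m_W=\lfloor\Theta\rfloor$ almost everywhere on every $C^1$ Lagrangian submanifold.

\begin{Theorem}\label{thm:key}
Let $W$ dominate $\xi$. For every chart, every $f_0\in\CF$ and almost all $z$, the function $f=f_0+f_z$ satisfies
$$
m_f(y)\leq m_W\big(y,df(y)\big)\quad\text{for all }y\in X .
$$
\end{Theorem}

We prove this theorem in Section \ref{sec:rect}.

\begin{proof}[Proof of Theorem \ref{thm:closure}]
Let $\bM(\xi)<\infty$. Call the multiplicity $m$ of an integral Lagrangian varifold $V$ a \emph{bound} for $\xi$ if the conclusion of Theorem \ref{thm:key} holds with $m$ in place of $m_W$.

If $m$ is a bound, then $V$ dominates $\xi$. Indeed, given a linear tomograph $f_s$, for almost all $(s,z)$ we have
$$
\p_\chi\Sigma_\eps(f_s+f_z)\leq\sum_{x\in K_{f_s+f_z}}m(x)\,\chi(\pi(x)).
$$
By \eqref{eq:crofton}, inequality \eqref{eq:dom} holds for $V$ and the tomograph $f_s+f_z$ for almost all small $z$. Both sides are continuous as $z\to0$.

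A countable infimum of bounds is a bound. Hence there is a bound $m$ of least mass, and it is almost everywhere less than or equal to any other bound. Let $V_\xi$ be its varifold. By Theorem \ref{thm:key} and \eqref{eq:mW},
\begin{equation}\label{eq:least}
\|V_\xi\|\leq\|W\|\quad\text{for every }W\text{ dominating }\xi .
\end{equation}
Thus $V_\xi$ is the smallest integral varifold dominating $\xi$, and $|V_\xi|=\bM(\xi)$. This description and Lemma \ref{lem:dom}(a) give $V_{\varphi\xi}=\varphi_\#V_\xi$.

Let $\xi_k$ be a sequence of bounded mass. By Lemma \ref{lem:dom}(c) it has a convergent subsequence. If $\xi_k\to\xi$, then every subsequential limit $W$ of $V_{\xi_k}$ dominates $\xi$ by Lemma \ref{lem:dom}(b). So $\bM(\xi)<\infty$, and \eqref{eq:least} gives (ii). With $U=M$, we obtain lower semi-continuity and compactness of sublevel sets.

For (iii), let $f_s$ be any tomograph and $\rho\in C_c(B)$ non-negative. Since $m$ is a bound, for almost all small $z$ the integral $\int\rho N(f_s+f_z)\,ds$ is at most the value of $\lambda_{V_\xi}(\rho\otimes1)$ for the tomograph $f_s+f_z$. The function $N$ is lower semi-continuous, so by Fatou's lemma the same holds for $z=0$. As $\rho$ is arbitrary, \eqref{eq:crofton} gives (iii).

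Finally, $\|V_L\|\leq\CH^n|_L$ by \eqref{eq:least}. Every point of $L$ lies on a member of $\CL$ transverse to $L$. Applying (iii) to tomographs through such members, we see that $V_L$ has multiplicity one almost everywhere on $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plateau}]
By Theorem \ref{thm:closure} there is a minimizer $\xi$, and $\bM(\xi)\leq\vol(L)$ for all $L\in\CL$. By (i), $|\varphi_\#V_\xi|=\bM(\varphi\xi)\geq|V_\xi|$. If some $K\in\CL$ missed $\supp\|V_\xi\|$, then so would all members of a small tomograph through $K$, contradicting (iii). In particular, $V_\xi\neq0$.
\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{sec:rect}

There are three steps. We first show that located actions depend only on the germ of the test Lagrangian. We then use this to prove that selectors are twice differentiable, so that the located points lie on countably many Lagrangian submanifolds. In the last step we bound their multiplicities.

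\subsubsection*{Step 1}

\begin{Lemma}\label{lem:local}
Let $A\subset X$ be compact, and let $\psi$ be generated by a Hamiltonian supported in $\CU\cap\pi^{-1}(A)$. For every $f_0$ and almost all $z$, the spectra of $\xi$ and $\psi\xi$ at $f=f_0+f_z$ have the same actions located at each $y\notin A$.

In particular, if $f_0,f_1\in\CF$ agree on an open set $O$, then for almost all $z$ the spectra $\CS(f_0+f_z)$ and $\CS(f_1+f_z)$ have the same actions located at each $y\in O$.
\end{Lemma}

\begin{proof}
Both $\xi$ and $\psi\xi$ have finite mass, so Lemma \ref{lem:reg} applies to them. Assume first that the Hamiltonian is non-negative. Let $g=g_j$ be supported outside $A$, and let $u>0$ be a small additional parameter. Lemma \ref{lem:square} applies to
$$
K_f,\quad\psi^{-1}K_f,\quad K_{f+ug},\quad\psi^{-1}K_{f+ug}.
$$
For almost all $(z,u)$, both $f$ and $f+ug$ are regular for $\xi$ and $\psi\xi$, and any two selectors at these corners with equal values have equal derivatives in $z$ and $u$. Equality of the $z$-derivatives means that they are located at the same point $y$. The $u$-derivative is $0$ at the first two corners and $g(y)$ at the last two. So an action at one of the first two corners, located at a point with $g(y)>0$, cannot occur at the last two. Hence it occurs at the other of the first two, with the same location. The sets $\{g_j>0\}$ in question cover $X\setminus A$.

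In general, choose a function $b\geq0$ supported over an arbitrarily small neighborhood of $A$ and equal to a large constant near the support of the Hamiltonian. Then $\varphi_b$ and $\varphi_b\psi$ are generated by non-negative Hamiltonians, and we compare both $\xi$ and $\psi\xi$ with $\varphi_b\psi\xi$. For the last assertion, use the flow of $(f_0-f_1)\circ\pi$, cut off.
\end{proof}

\subsubsection*{Step 2}
For $w\in\R^d$ set $\ell_w=w\cdot\iota$. These are the directions of the first $d$ coordinates of $z$. So it suffices to prove Theorem \ref{thm:key} for $f_0+f_z+\ell_w$ and almost all $(z,w)$.

Below we apply Lemmas \ref{lem:reg} and \ref{lem:local} to countably many finite-dimensional families, none of which depends on $z$. By Fubini's theorem, for almost every $z$ their conclusions hold for almost all members of all these families. Fix such a $z$, and write $f=f_0+f_z$ and $K_w=K_{f+\ell_w}$. For a selector $c$, write $c(w)=c(f+\ell_w)$. If $f+\ell_w$ is regular and $c(w)$ is located at $y(w)$, then $\nabla c(w)=\iota(y(w))$.

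\begin{Lemma}\label{lem:C2}
Up to a null set, the domain of $c(w)$ is a countable union of measurable sets on each of which $(c,\nabla c)$ agrees with the one-jet of a $C^2$ function.
\end{Lemma}

\begin{proof}
For an open interval $J$ with rational ends, let $E$ be the set of $w$ such that $f+\ell_w$ is regular and $c(w)$ is the only action in $J$. These sets cover almost all of the domain. Let $U_r(w)$ be the $r$-neighborhood of $K_w$. For almost every $w_0$,
\begin{equation}\label{eq:max}
\mu\big(U_r(w_0)\big)\leq\Lambda r^n\quad\text{for some }\Lambda\text{ and all small }r .
\end{equation}
To see this, let $\sigma_x$ be as in \eqref{eq:density} for the tomograph $f+\ell_w$, and consider the locally finite measure $\bar\mu=\int\sigma_x\,d\mu(x)$ in the $w$-space. If $x\in U_r(w_0)$, then $\sigma_x(B_{Cr}(w_0))\geq r^{d-n}/C$. So $r^{-n}\mu(U_r(w_0))\leq Cr^{-d}\bar\mu(B_{Cr}(w_0))$, which is bounded at almost every $w_0$ by Lebesgue's differentiation theorem.

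Fix a density point $w_0\in E$ satisfying \eqref{eq:max}, and a small $\eta>0$ depending only on $d$. From now on $r$ is a small power of $1/2$, $B_r=B_r(w_0)$, and constants do not depend on $r$. We claim that
\begin{equation}\label{eq:second}
\big|c(w+u)-c(w)-\nabla c(w)\cdot u\big|\leq Cr^2
\end{equation}
for all pairs $(w,w+u)\in B_r\times B_r$ outside a set of relative measure $\eta$.

Choose a smooth function $\zeta\geq0$ with $\zeta(t)=0$ for $t\leq0$ and $\zeta(t)=t-1/2$ for $t\geq1$. For $|u|\leq2r$ and $|\kappa|\leq Cr$, define
$$
h=r^2\zeta\big((\ell_u-\kappa)/r^2\big),\qquad Y=\{\kappa\leq\ell_u\leq\kappa+r^2\}\subset X .
$$
Then $\|h\|_{C^1}\leq Cr$ and $\|h\|_{C^2}\leq C$. Let $n(w,u,\kappa)$ be the number of points of $\CS(f+\ell_w+h)$ located in the slab $Y$. Apply Lemma \ref{lem:reg}(b) to the tomograph $w\mapsto f+h+\ell_w$. The determinant in \eqref{eq:density} is bounded, so
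$$
\int_{B_r}n(w,u,\kappa)\,dw\leq Cr^{d-n}\mu\big(U_{Cr}(w_0)\cap\pi^{-1}(Y)\big).
$$
A given point lies in $Y$ for a set of $\kappa$ of length $r^2$. Hence, by \eqref{eq:max},
$$
\int_{B_r}\int n(w,u,\kappa)\,d\kappa\,dw\leq Cr^{d+2}.
$$
Now use Chebyshev's inequality and the fact that $w_0$ is a density point. Outside a set of pairs of relative measure $\eta/2$, both $w$ and $w+u$ lie in $E$, and $n(w,u,\kappa)=0$ for all $\kappa$ outside a set of length $C_1r^2$.

For almost every such pair, we can choose $\kappa$ with $n(w,u,\kappa)=0$ and
\begin{equation}\label{eq:kappa}
\ell_u(y(w))-(C_1+1)r^2<\kappa<\ell_u(y(w)),
\end{equation}
and such that $f+\ell_w+h$ is regular and the conclusion of Lemma \ref{lem:local} holds on both sides of $Y$. The action $a=c(f+\ell_w+h)$ is within $O(r)$ of $c(w_0)$, and it is located at a point $y\notin Y$.

Suppose that $\ell_u(y)<\kappa$. Then $h=0$ near $y$. By Lemma \ref{lem:local}, $a$ is an action of $f+\ell_w$ located at $y$. It lies in $J$, so $y=y(w)$, contradicting \eqref{eq:kappa}.

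Therefore $\ell_u(y)>\kappa+r^2$, and $\ell_w+h=\ell_{w+u}-\kappa-r^2/2$ near $y$. By Lemma \ref{lem:local}, $a+\kappa+r^2/2$ is an action of $f+\ell_{w+u}$. It lies in $J$, so it equals $c(w+u)$. On the other hand, $a\geq c(w)$ by \eqref{eq:mono}. With \eqref{eq:kappa}, we get
$$
c(w+u)\geq c(w)+\kappa\geq c(w)+\nabla c(w)\cdot u-(C_1+1)r^2 .
$$
The opposite inequality follows in the same way from $h=-r^2\zeta((\ell_{-u}-\kappa)/r^2)$, with $\kappa$ slightly less than $\ell_{-u}(y(w))$. In that case $c(w)\geq a=c(w+u)+\kappa+r^2/2$. This proves \eqref{eq:second}.

Freezing a suitable $w$ in \eqref{eq:second}, we find an affine function $A_r$ with $|c-A_r|\leq Cr^2$ on a subset of $B_r$ of relative measure at least $1-2\eta$. An affine function which is bounded by $\delta$ on a definite fraction of a ball is bounded by $C\delta$ on the ball. Hence $|A_r-A_{r/2}|\leq Cr^2$ on $B_r$. Summing over the scales, we see that $A_r$ converges to an affine function $A^{w_0}$ with $|A_r-A^{w_0}|\leq Cr^2$ on $B_r$. Since $c$ is differentiable at $w_0$, this limit is its first Taylor polynomial. Thus there are $C$ and $r_0$ such that, for $r\leq r_0$,
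$$
|c-A^{w_0}|\leq Cr^2\quad\text{on a subset of }B_r(w_0)\text{ of relative measure at least }1-2\eta .
$$
Group the points $w_0$ into countably many sets according to $C$ and $r_0$. If $w_0,w_1$ are in the same set and $r/2<|w_0-w_1|\leq r\leq r_0$, then the two good subsets overlap in a definite fraction of $B_r(w_0)$. So $|A^{w_0}-A^{w_1}|\leq C'r^2$ on $B_r(w_0)$. By Whitney's theorem \cite[Ch.\ VI]{St}, the jets $(c,\nabla c)$ on this set extend locally to a $C^{1,1}$ function. Such a function agrees with a $C^2$ function outside a set of arbitrarily small measure \cite[3.1.15]{Fe}.
\end{proof}

\subsubsection*{Step 3}
Cover $X$ by finitely many open sets $O$ on each of which $n$ of the components of $\iota$ form a coordinate system $y$. Split $w=(v,w')$ accordingly, with $v\in\R^n$, and fix a generic $w'$. Over $O$, use the symplectic coordinates $(y,v)$, where $v=p-d(f+\ell_{(0,w')})$. Then $K_{(v,w')}$ is a level set of $v$. The density \eqref{eq:density} of this $n$-parameter tomograph over $O$ is $\rho\,|dv|$, where $|dv|=|dv_1\wedge\cdots\wedge dv_n|$.

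By Lemma \ref{lem:C2}, almost all pairs consisting of a parameter $v$ and a point of $O$ where some action is located fall into countably many families of the following kind. We have a measurable set $E'\subset\R^n$, a $C^2$ function $\tilde c(v)$, an integer $m\geq1$ and an open set $J\subset\R/\theta\Z$. For $v\in E'$, exactly $m$ points of the spectrum are located at $y(v)=\nabla\tilde c(v)\in O$, and these are precisely the points with action in $J$.

The points $x(v)=(y(v),v)$ lie on the $C^1$ Lagrangian submanifold $S=\{y=\nabla\tilde c(v)\}$. Since $m_W=\lfloor\Theta\rfloor$ almost everywhere on $S$, it remains to prove that
\begin{equation}\label{eq:mult}
m\leq\Theta(x(v))\quad\text{for almost all }v\in E'.
\end{equation}

Let $v_0\in E'$ be a density point such that the blow-ups of $\mu$ at $x_0=x(v_0)$ converge to $\Theta(x_0)\CH^n|_P$, where $P=T_{x_0}S$. Translate the coordinates so that $x_0=0$. The idea is to turn the test Lagrangians near $x_0$ until they are orthogonal to $P$.

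Let $P^\perp$ be the orthogonal complement of $P$ in the metric at $x_0$. Both $P^\perp$ and $\{v=0\}$ are Lagrangian complements of $P$. So there is a quadratic form $q$, vanishing to second order along $P$, whose time-one map $T$ sends $P^\perp$ to $\{v=0\}$. Let $\beta$ be a cut-off function equal to $1$ near $P\cap\{|v|\leq1\}$, and let $\psi_r$ be generated by $r^2(\beta q)(x/r)$. Then $\psi_1$ fixes $P$ pointwise, and $D\psi_1=T$ along $P\cap\{|v|\leq1\}$.

Choose $C$ so large that the ball $\{|y|<Cr\}$ contains the projection of the support of this Hamiltonian, and contains $y(v)$ for $|v|\leq r$. Let $\rho(v)\geq0$ be continuous and supported in the unit ball. Let $0\leq\chi(y)\leq1$ be a cut-off function equal to $1$ for $|y|\leq C$. We claim that for small $r$
\begin{equation}\label{eq:turn}
m\int_{E'}\rho(v/r)\,dv\leq\int\psi_r^*\big(\rho(v/r)\,\chi(y/r)\,|dv|\big)\,dW .
\end{equation}

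The right-hand side is continuous in the Hamiltonian. So we may replace $\psi_r$ by a nearby map $\psi$ generated by a member of a countable set of Hamiltonians on $\CU$, chosen in advance and dense with control of supports. Then Lemmas \ref{lem:reg} and \ref{lem:local} are available for $\psi\xi$ and almost all $v$.

Let $v\in E'$ and $|v|\leq r$. By \eqref{eq:stab}, the spectrum of $\psi\xi$ at $v$ is within $O(r)$ of the spectrum of $\xi$ at $0$. So it has at least $m$ points with action in $J$. None of them is located outside $\{|y|\leq Cr\}$. Otherwise, by Lemma \ref{lem:local}, the spectrum of $\xi$ at $v$ would have an action in $J$ located away from $y(v)$. Now Lemma \ref{lem:reg}(b), applied to $\psi\xi$ and $\psi_\#W$, gives \eqref{eq:turn}.

Divide \eqref{eq:turn} by $r^n$ and let $r\to0$. The left-hand side tends to $m\int\rho\,dv$. Let $\Phi(x)$ be the maximum of the density $\psi_1^*(\rho\chi|dv|)$ over the frames at $x$ which are orthonormal in the constant metric of $T_{x_0}M$. This function is continuous and compactly supported. So the upper limit of the right-hand side is at most $\Theta(x_0)\int_P\Phi\,d\CH^n$.

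The linear map $v\circ T$ has kernel $P^\perp$ and agrees with $v$ on $P$. Hence $T^*|dv|$ attains its maximum on frames of $P$, where it equals $|dv|$. Therefore $\int_P\Phi\,d\CH^n\leq\int\rho\,dv$. This proves \eqref{eq:mult} and Theorem \ref{thm:key}. \qed

\section{Compactness in cotangent bundles}\label{sec:compact}

Let $b_\eps(L,K)$ be the number of bars of length greater than $\eps$, and let $K_f\subset T^*Q$ be the graph of $df$. We prove the following criterion.

\begin{Theorem}\label{thm:criterion}
Consider a family of closed exact Lagrangians $L\subset D$. If $b_\eps(L,K_f)$ is bounded on this family for each $f\in C^\infty(Q)$ and $\eps>0$, then the family is totally bounded for the $\gamma$-distance.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
By stability, $|L\cap K_{f+\ell_w}|\geq b_\eps(L,K_f)$ for almost all small $w$. Crofton's formula then gives $b_\eps(L,K_f)\leq C(f,\eps)\vol(L)$, and Theorem \ref{thm:criterion} applies.
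\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compl}]
Let $\xi_k\in\hat\CL_D$ have bounded mass, and choose $L_k\in\CL$ contained in $D$ with $d_\gamma(L_k,\xi_k)\to0$. By Lemma \ref{lem:dom}(c) and stability, the $L_k$ satisfy the hypothesis of Theorem \ref{thm:criterion}. So $\xi_k$ has a convergent subsequence. The sublevel sets are closed by Theorem \ref{thm:closure}.

The $\gamma$-support of $\xi$ is the complement of the union of the open sets $U$ such that all Hamiltonian flows supported in $U$ fix $\xi$; see \cite{Vi22,AGHIV}. For such a $U$, these flows preserve $V_\xi$. If $\|V_\xi\|(U)>0$, then translating a piece of $V_\xi$ transversally produces infinitely many disjoint pieces whose masses are bounded away from zero. This is impossible, so $U$ misses $\supp\|V_\xi\|$.

Conversely, let $\varphi^t$ be supported away from $\supp\|V_\xi\|$. For $K\in\CL$ we have $d_\gamma(\xi,K)=c_+(K)-c_-(K)$, where the spectral invariants $c_\pm$ are Hofer-Lipschitz in $K$. Modulo $\theta$, they are actions of weight $\theta$ in $\CS(\xi,K)$. In a chart centered at $K$ and for small $t$, we have $\varphi^tK=K_h$, where $h$ is $C^1$-small and vanishes on a fixed neighborhood of $K\cap\supp\|V_\xi\|$. For almost all $s\in[0,1]$ and small $z$, all actions of $sh+f_z$ are located at points of $\supp\|V_\xi\|$, so $\p_hc_\pm=0$ there. Hence $c_\pm(\varphi^tK)$ is locally constant in $t$. Thus $d_\gamma(\xi,\varphi^1K)=d_\gamma(\xi,K)$ for all $K$. Letting $K\to\xi$, we get $\varphi^1\xi=\xi$.
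\end{proof}

The rest of the section is the proof of Theorem \ref{thm:criterion}.

\subsubsection*{Step 1}
We work in the Tamarkin category of sheaves of $\F_2$-vector spaces on $Q\times\R_t$; see \cite{Gu} and the summary in \cite{AGHIV}. It has translations $T_c$ and natural morphisms $\tau_c\colon F\to T_cF$ for $c\geq0$. We write $\mathbf k_A$ for the constant sheaf on $A$ extended by zero. We say that $F$ is an \emph{$\eps$-retract} of $P$ if $\tau_\eps\colon F\to T_\eps F$ factors through $P$. We use the following known facts.
\begin{itemize}
\item[(S1)] \cite{Gu,Vi19} A closed exact Lagrangian $L$ has a sheaf quantization $F_L$, defined up to translation and degree shift, with reduced micro-support $L$. The quantization of $K_{-f}$ is $\mathbf k_{\{t\geq f\}}$. The persistence module $c\mapsto\Hom^*(F_K,T_cF_L)$ has the Floer barcode of the pair, and $d_\gamma(K,L)$ is the distance between the left ends of two of its infinite bars. For $K=L$, it equals $H^*(Q)$ for $c\geq0$ and vanishes for $c<0$.
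\item[(S2)] \cite[Sect.\ 4]{AI} Suppose that a sheaf on $U\times\R_t\times I_s$, where $I\supset[0,1]$, has micro-support in $\{|\sigma|\leq\eps'\tau\}$, where $\tau,\sigma$ are dual to $t,s$ and $\eps'<\eps$. Then each of its restrictions to $s=0$ and $s=1$ is a $2\eps$-retract of the $\eps$-translate of the other.
\item[(S3)] \cite[Thm.\ 3.1]{BPS} For an exact sequence $A\to B\to C$ of persistence modules with finite barcodes bounded from the left, $b_{2\eps}(B)\leq b_\eps(A)+b_\eps(C)$.
\end{itemize}

\begin{Lemma}\label{lem:retract}
Let $A\to B\to C\xrightarrow{\p}A[1]$ be an exact triangle. If $A$ and $C$ are $\eps$-retracts of $P$ and $P'$, then $B$ is a $4\eps$-retract of an extension of $P'$ by $T_\eps P$.
\end{Lemma}

\begin{proof}
Write $\tau_\eps=r_Ai_A$ and $\tau_\eps=r_Ci_C$ for the two factorizations. We suppress translations of morphisms. Complete $\p'=i_A\p\,r_C\colon P'\to T_\eps P[1]$ to a triangle $T_\eps P\to B'\to P'$. By naturality of $\tau_\eps$, the pairs $(\tau_\eps i_A,i_C)$ and $(r_A,\tau_\eps r_C)$ commute with the connecting maps. So they extend to morphisms of triangles, giving $B\to B'\to T_{2\eps}B$. Let $u$ be the composition. Then $u-\tau_{2\eps}$ is part of a morphism of triangles which vanishes on $A$ and $C$, so its square is zero. In characteristic two this says that $\tau_{4\eps}=u^2$, which factors through $B'$.
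\end{proof}

\subsubsection*{Step 2}
Fix a small $\eps>0$. For $L$ in our family, let $F=F_L$ and let $G$ be the cone of $\tau_1\colon F\to T_1F$. Below, ``bounded'' means bounded independently of $L$.

Since $L\subset D$, the micro-supports of $F$ and $G$ lie in a fixed cone $\{|p|\leq C\tau\}$. Triangulate $Q$ so finely that every open simplex $\Delta$ lies in a small coordinate ball $U$, with center $x$. Pull $F$ back by the radial contraction of $U$ to $x$ and apply (S2). We see that each of $F|_{U\times\R}$ and $\mathbf k_U\boxtimes F_x$ is a $2\eps$-retract of the $\eps$-translate of the other, where $F_x=F|_{\{x\}\times\R}$. The same holds for $G$.

After a $C^\infty$-small Hamiltonian perturbation, we may assume that $L$ is transverse to the finitely many fibers and graphs used below. Then $F_x$ is a finite direct sum of sheaves $\mathbf k_{[a,b)}[j]$ with $b\leq\infty$. We claim that the number of summands of length greater than $4\eps$ is bounded.

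Choose $f\colon Q\to[0,1]$, equal to $1$ outside a compact subset of $U$, such that $\{f\leq t\}$ is non-empty and contractible for $0\leq t<1$. Let $E=\mathbf k_{\{f\leq t<1\}}$, the kernel of $\mathbf k_{\{t\geq f\}}\to\mathbf k_{\{t\geq1\}}$. By (S1), (S3) and the hypothesis, the module $c\mapsto\Hom^*(E,T_cF)$ has boundedly many bars longer than $2\eps$. The module $\Hom^*(E,T_c(\mathbf k_U\boxtimes F_x))$ is a $2\eps$-retract of a translate of it. So it has boundedly many bars longer than $4\eps$, because $b_\eps$ does not increase under passing to submodules and quotients.

The proper push-forward of $E$ to $\R$ is $\mathbf k_{[0,1)}$. By Verdier duality, the last module is $\Hom^*(\mathbf k_{[0,1)},T_cF_x)$ up to a degree shift. Each summand $\mathbf k_{[a,b)}[j]$ of $F_x$ contributes to it a bar of length $\min\{b-a,1\}$. This proves the claim.

Each summand of $F_x$ also contributes at most two summands to $G_x$, of that same length. Discard the short ones and round the ends of the others up to $\eps\Z$. We conclude that the restriction of $G$ to $\Delta\times\R$, extended by zero, is a $6\eps$-retract of a direct sum of boundedly many \emph{blocks}
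$$
\mathbf k_{\Delta\times[a,b)}[j],\qquad a,b\in\eps\Z,\quad0<b-a\leq2 .
$$
Now filter $G$ by the skeleta of the triangulation and apply Lemma \ref{lem:retract} $n$ times. With $\eta=6\cdot4^n\eps$, the sheaf $G$ is an $\eta$-retract of an iterated extension $P$ of boundedly many blocks. We take $\eps$ so small that $\eta<1/2$.

\subsubsection*{Step 3}
The positions $a$ and degrees $j$ of the blocks are not yet bounded. However, there is a constant $C$ such that $\Hom^1$ between two blocks vanishes if their positions or their degrees differ by more than $C$. Group the blocks of $P$ into clusters, joining two blocks when both differences are at most $C$. By induction on the number of blocks, $P=\bigoplus P_\alpha$, where $P_\alpha$ is an iterated extension of the blocks of one cluster.

By (S1) and the long exact sequences of the cone,
\begin{equation}\label{eq:FG}
\Hom^*(F,T_cG)=H^*(Q)\ \text{ for }-1\leq c<0,\quad\text{and it vanishes otherwise}.
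\end{equation}
It follows that $\Hom^0(G,T_\eta G)\cong H^0(Q)=\F_2$. The morphism $\tau_\eta$ is a sum of morphisms factoring through the $P_\alpha$, so it equals one of them. Thus $G$ is an $\eta$-retract of a single $P_\alpha$.

After translating $F$ and shifting its degree, the blocks of this $P_\alpha$ come from a fixed finite list. The blocks are constructible with compact support, so all morphism groups between their iterated extensions are finite-dimensional over $\F_2$, and hence finite. Therefore $P_\alpha$ is isomorphic to one of finitely many objects $P_0$. We have obtained a factorization
$$
G\xrightarrow{\,i\,}P_0\xrightarrow{\,r\,}T_\eta G,\qquad ri=\tau_\eta .
$$
The morphism $e=ir\colon P_0\to T_\eta P_0$ also ranges over a finite set. So our family splits into finitely many classes according to the pair $(P_0,e)$.

Let $L$ and $L'$ be in the same class, and mark the objects of $L'$ with primes. The composition of $ri'\colon G'\to T_\eta G$ with $r'i\colon G\to T_\eta G'$ is
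$$
r'(ir)i'=r'(i'r')i'=\tau_{2\eta}.
$$
Let $[s,\infty)$ be an infinite bar of $\Hom^*(F,T_cF')$. It gives a class in $\Hom^*(F,T_cG')$ which persists for $s-1<c<s$. For $s-1<c<s-2\eta$, the structure map from level $c$ to level $c+2\eta$ is therefore non-zero, and it factors through $\Hom^*(F,T_{c+\eta}G)$. By \eqref{eq:FG}, $(s-1+\eta,s-\eta)\subset[-1,0)$, that is, $|s|\leq\eta$. By (S1), $d_\gamma(L,L')\leq2\eta$. Since $\eta$ is arbitrarily small, the family is totally bounded. \qed

\end{document}
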